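\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\newtheorem{cor}[propn]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[propn]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notation}{Notation and conventions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fI}{\mathfrak{I}}
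\newcommand{\Mat}{\mathrm{M}_d}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\wot}{\mathbin{\overline{\otimes}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Quantum noises and stationary dilations]
{A L\'evy--It\^o theorem for quantum noises,\\ and stationary dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The von Neumann algebras on Boson Fock space which factorise in time are classified. Each is, in a unique way, the tensor product of a quasifree algebra and a Poisson algebra. This gives complete invariants for quantum white noises with commuting independent increments, and extends the Araki--Woods theorem on non-atomic Boolean algebras of type~I factors to tensor factorisations of arbitrary factors. The quantum dynamical semigroups on a matrix algebra which have a stationary dilation are then characterised by a L\'evy--Khinchin formula. All of them come from quantum Langevin equations with thermal quasifree and Poisson noise, but some are not limits of energy-conserving repeated interactions with type~I particles.
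\end{abstract}

\maketitle

\section{Introduction}

Quantum stochastic calculus on Boson Fock space has been built around a short list of noises. Hudson and Parthasarathy \cite{HuP} use all the bounded operators, which describes a reservoir at zero temperature. At non-zero temperature only a subalgebra is available. Quasifree calculus \cite{HuL,LiM} uses an Araki--Woods algebra, and the quantum Poisson processes of Frigerio and Maassen \cite{FrM} use an algebra built from a weight. Attal and Joye \cite{AtJ} found that quasifree noise emerges from repeated interactions with thermal particles. Belton, Gnacik, Lindsay and Zhong \cite{BGLZ} extended this to a large class of quantum random walks, and studied when the covariance of the noise is determined by the cocycle.

Two general questions lie behind this work. Which quantum noises are there? And which irreversible evolutions can a reservoir in equilibrium produce? We answer the first for all noises inside Fock space, and the second for all finite-dimensional systems.

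Call a von Neumann algebra $M$ on Fock space a \emph{noise algebra} if it is the tensor product of its past and future parts at every time. Our first main result, Theorem~\ref{thm:4.1}, states that
\[
M=R(H)\wot\mathbb{P}(N,\eta)
\]
for unique data $(H,N,\eta)$. Here $R(H)$ is the quasifree algebra of a real subspace $H$, and $\mathbb{P}(N,\eta)$ is the Poisson algebra of a normal semifinite weight $\psi$, with GNS map $\eta$, on a von Neumann algebra $N$. The pair $(N,\psi)$ is the L\'evy measure of the noise. We do not assume that $M$ is stationary, that it is a factor, or that the vacuum is cyclic or separating. Thus the list above is complete, once arbitrary real subspaces and weights are allowed. As consequences we classify quantum white noises with commuting independent increments (Theorem~\ref{thm:4.6}) and describe all non-atomic tensor factorisations of factors over the Borel sets (Corollary~\ref{cor:4.3}).

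Two extreme cases were known. For commutative algebras this is the L\'evy--It\^o decomposition of a continuous product of probability spaces \cite{Fel,Tsi}. For type~I factors it is the theorem of Araki and Woods \cite{ArW}, completed by Vidmar \cite{Vid}; Arveson's classification of type~I product systems \cite{Arv} is the stationary version. Between these extremes, Hellmich, K\"ostler and K\"ummerer \cite{HKK} raised the problem of describing non-commutative white noises, and Liebscher \cite[Section~7.3]{Lie} considered product systems of $W^*$-algebras. Poisson algebras of faithful weights, including sufficient conditions for them to be factors, were studied by Chen and Junge \cite{ChJ}. At the level of differentials, Belavkin \cite{Bel} split vacuum and thermal It\^o algebras, and general ones under a closability condition, into Brownian and L\'evy parts; Yang \cite{Yan} uses a related splitting in free probability. The main new step is Theorem~\ref{thm:3.6}: an algebra which is only assumed to factorise is generated by its differentials. It plays the part of Cartan's closed subgroup theorem.

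Our second main result, Theorem~\ref{thm:5.2}, concerns K\"ummerer's dilation problem \cite{Kum} in continuous time. A quantum dynamical semigroup on a matrix algebra has a stationary dilation, with noise of any kind, if and only if its generator is the sum of a Hamiltonian term, a detailed-balance term and a compensated jump term. In that case it has a Markov dilation which solves a quantum Langevin equation with thermal quasifree and Poisson noise. Dilations were constructed for detailed-balance generators by Frigerio and Gorini \cite{FrG}, and for jump generators in \cite{FrM}. K\"ummerer and Maassen \cite{KuM} characterised the semigroups which have a dilation with commutative noise, and Haagerup and Musat \cite{HaM} gave a trace-preserving semigroup with no dilation at all. Recently Luo \emph{et al.}\ \cite{LCH} related thermodynamically consistent master equations to energy-conserving collision models and Markovian thermal operations. In Theorem~\ref{thm:5.2} the reservoir is an arbitrary von Neumann algebra. This generality is needed: by Theorem~\ref{thm:5.7}, which relies on the failure of Connes embedding \cite{JNVWY}, particles with observable algebra $B(\mathfrak p)$ do not produce all such semigroups.

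Section~\ref{sec:2} classifies closed It\^o algebras. Section~\ref{sec:3} shows that a noise algebra is generated by its It\^o algebra, and Section~\ref{sec:4} combines these two results. Section~\ref{sec:5} treats dilations and quantum random walks. Noises which are not generated by cocycles exist even in the commutative case \cite{Tsi}; they are outside the scope of this article.

\begin{notation}
Hilbert spaces are complex and separable, and inner products are linear on the right. The closed complex linear span of a set $S$ is $[S]$. For a weight $\psi$ on $N$ we write $\fn_\psi:=\{T\in N:\psi(T^*T)<\infty\}$; the weight is \emph{semifinite} if $\fn_\psi$ is ultraweakly dense. An operator on a closed subspace is extended by zero when necessary. Standard facts on tensor products, weights and modular theory may be found in \cite{Tak}.
\end{notation}

\section{It\^o algebras}\label{sec:2}

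Fix a Hilbert space $\K$. Let $\fI(\K)$ be the set of triples $a=(\xi_a,\zeta_a,T_a)\in\K\times\K\times B(\K)$, with coordinatewise addition and
\[
\lambda a:=(\lambda\xi_a,\overline\lambda\zeta_a,\lambda T_a),\qquad
a^*:=(\zeta_a,\xi_a,T_a^*),\qquad
ab:=(T_a\xi_b,\,T_b^*\zeta_a,\,T_aT_b).
\]
Give $\fI(\K)$ the product of the weak, weak and ultraweak topologies. The involution is continuous and the product is separately continuous.

\begin{defn}\label{defn:2.1}
An \emph{It\^o algebra} on $\K$ is a closed $*$-subalgebra of $\fI(\K)$. Elements $a$ and $b$ \emph{commute} if $ab=ba$ and $\ip{\zeta_a}{\xi_b}=\ip{\zeta_b}{\xi_a}$. The set of elements commuting with every element of a set $\fs$ is denoted $\fs'$.
\end{defn}

\begin{rem}
The triple of an operator
$F=\left[\begin{smallmatrix}\alpha&\langle\zeta|\\ |\xi\rangle&T\end{smallmatrix}\right]$
on $\C\oplus\K$ is $(\xi,\zeta,T)$. The product of triples corresponds to the quantum It\^o product
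$F\bullet G:=F\left[\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right]G$.
The triples of $F$ and $G$ commute exactly when $F\bullet G=G\bullet F$.
\end{rem}

\begin{defn}\label{defn:2.2}
\emph{Characteristics} $\chi=(H,N,\eta)$ on $\K$ consist of an orthogonal decomposition $\K=\K_g\oplus\K_p$, a closed real subspace $H$ of $\K_g$, a von Neumann algebra $N$ on $\K_p$ with a normal semifinite weight $\psi$, and a linear map $\eta:\fn_\psi\to\K_p$ such that
\[
\eta(ST)=S\eta(T)\quad\text{and}\quad\|\eta(T)\|^2=\psi(T^*T)
\qquad\text{for all }S\in N,\ T\in\fn_\psi.
\]
Let $\fa_\chi$ be the complex linear span of the self-adjoint triples
\[
(h,h,0)\quad(h\in H)\qquad\text{and}\qquad(\eta(T),\eta(T),T)\quad(T=T^*\in\fn_\psi).
\]
Set $\K_0:=H\cap\ri H$ and $H':=\{k\in\K_g:\operatorname{Im}\ip hk=0\text{ for all }h\in H\}$.
\end{defn}

We identify $T\in B(\K_0)$ with $(0,0,T)$. Recall that $H''=H$ and $[H']=\K_g\ominus\K_0$.

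\begin{propn}\label{prop:2.3}
Let $\fa$ be an It\^o algebra which contains no non-zero element of the form $(\xi,0,0)$. Then $\fa=\fa_\chi$ for some characteristics $\chi$ with $\K_0=\{0\}$.
\end{propn}

\begin{proof}
Let $H:=\{h:(h,h,0)\in\fa\}$ and $\mathcal B:=\{T_a:a\in\fa\}$. Set $\K_p:=[\mathcal B\K]$ and $\K_g:=\K_p^\perp$, and let $N$ be the ultraweak closure of the $*$-algebra $\mathcal B$, acting on $\K_p$. The identities
\[
(h,h,0)-\ri(\ri h,\ri h,0)=(2h,0,0)\qquad\text{and}\qquad a\,(h,h,0)=(T_ah,0,0)
\]
show that $H\cap\ri H=\{0\}$ and $H\subseteq\K_g$.

Let $a=(\xi,\xi,T)\in\fa$ be self-adjoint. Taking powers of $a$ shows that $(f(T)\xi,f(T)\xi,f(T)T)\in\fa$ for every real polynomial $f$. As $\fa$ is closed, the same holds for every bounded real Borel function. With $f=1_{\{0\}}$ we obtain $f(T)\xi\in H$, while $\xi-f(T)\xi\in[T\K]\subseteq\K_p$. Hence $\fa$ is the direct sum of the span of the triples $(h,h,0)$ and the $*$-algebra $\{a\in\fa:\xi_a,\zeta_a\in\K_p\}$. The map $a\mapsto T_a$ is injective on the latter, because $H\cap\K_p=\{0\}$. So this algebra equals
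\[
\{(\eta(T),\eta(T^*),T):T\in\mathcal B\}
\]
for a linear map $\eta:\mathcal B\to\K_p$ such that $\eta(ST)=S\eta(T)$.

Let $\mathcal G$ be the closure of the graph of $\eta$ in $N\times\K_p$, for the ultraweak and weak topologies. By separate continuity, $\mathcal G$ is a left $N$-module and
\begin{equation}\label{eq:2.1}
(S^*\xi,\,T^*\zeta,\,S^*T)\in\fa\qquad\text{for all }(S,\zeta),(T,\xi)\in\mathcal G.
\end{equation}
If $T=0$ then \eqref{eq:2.1} forces $S^*\xi=0$ for all $S\in\mathcal B$, so $\xi=0$. Thus $\mathcal G$ is the graph of a closed module map, again denoted $\eta$, on a dense left ideal $\fn$ of $N$.

For $A\in N_+$ set $\psi(A):=\|\eta(A^{1/2})\|^2$ if $A^{1/2}\in\fn$, and $\psi(A):=\infty$ otherwise. Suppose $C=A+B$ with $A,B\in N_+$. There are $v,w\in N$ such that $A^{1/2}=vC^{1/2}$, $B^{1/2}=wC^{1/2}$ and $v^*v+w^*w$ is the support of $C$. Then $C^{1/2}=v^*A^{1/2}+w^*B^{1/2}$. It follows that $C^{1/2}\in\fn$ if and only if $A^{1/2},B^{1/2}\in\fn$, and that $\psi(C)=\psi(A)+\psi(B)$. So $\psi$ is a weight. If $A_j\uparrow A$ and $\sup_j\psi(A_j)<\infty$, then $A_j^{1/2}\to A^{1/2}$ strongly and $\eta(A_j^{1/2})$ has a weak cluster point. Closedness gives $\psi(A)\le\sup_j\psi(A_j)$, so $\psi$ is normal. By polar decomposition, $\fn_\psi=\fn$ and $\psi(T^*T)=\|\eta(T)\|^2$.

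We now have characteristics with $\fa\subseteq\fa_\chi$. Conversely, let $T=T^*\in\fn$ and $q_n:=1_{(1/n,\infty)}(|T|)\in NT$. Taking $S=q_n$ in \eqref{eq:2.1} gives $(q_n\eta(T),q_n\eta(T),q_nT)\in\fa$. The projections $q_n$ increase to the support of $T$, which fixes $\eta(T)$. Therefore $(\eta(T),\eta(T),T)\in\fa$.
\end{proof}

The next result will give uniqueness.

\begin{propn}\label{prop:2.4}
Let $\chi$ be characteristics, and set $\fb_\chi:=\{b\in\fa_\chi':T_b\in0\oplus N'\}$. Then $\fb_\chi'\subseteq\fa_\chi+B(\K_0)$. Furthermore, any space lying between $\fa_\chi$ and $\fa_\chi+B(\K_0)$ determines $\chi$.
\end{propn}

\begin{proof}
Let $\fr$ be the left ideal of those $v\in N'$ for which there is $c_v\in\K_p$ with
\[
v\eta(S)=Sc_v\qquad\text{for all }S\in\fn_\psi.
\]
Let $q\in N'$ be the projection onto $[\eta(\fn_\psi)]$, so that $1-q\in\fr$. A normal weight is a sum of normal positive functionals \cite{Haa,PeT}; write $\psi=\sum_j\omega_j$. Let $(\pi_j,\Omega_j)$ be the GNS representation of $\omega_j$. The map $\eta(S)\mapsto\pi_j(S)\Omega_j$ extends to an intertwining contraction with dense range, which we take to be zero on $(1-q)\K_p$. Let $w_jv_j$ be its polar decomposition, with $v_j\ge0$. Then $v_j\in\fr$, the vector $c_{v_j}=w_j^*\Omega_j$ implements $\omega_j$, and $\sum_jv_j^2=q$. In particular the elements of $\fr$ have no common kernel, so $\fr$ is ultraweakly dense in $N'$.

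The space $\fb_\chi$ contains the triples
\[
(k,k,0)\quad(k\in H')\qquad\text{and}\qquad(v^*c_w,\,w^*c_v,\,v^*w)\quad(v,w\in\fr).
\]
This is clear for the first family. For the second, if $S=S^*\in\fn_\psi$ then $Sv^*c_w=v^*w\eta(S)$, likewise with $v$ and $w$ exchanged, and
$\ip{\eta(S)}{v^*c_w}=\ip{c_v}{Sc_w}=\ip{w^*c_v}{\eta(S)}$.

As $\fb_\chi$ is $*$-invariant, it suffices to consider a self-adjoint element $(\xi,\xi,T)$ of $\fb_\chi'$. Write $\xi=\xi_g+\xi_p$. Commutation with the first family shows that $\xi_g\in H''=H$ and that $T$ vanishes on $\K_g\ominus\K_0$. Commutation with the second shows that $T$ commutes with $0\oplus N'$. Hence $T=T_0+T_p$ with $T_0\in B(\K_0)$ and $T_p\in N$. Comparing first components gives $v^*T_pc_w=v^*w\xi_p$ for all $v,w\in\fr$, and so $T_pc_w=w\xi_p$. Therefore
\[
\psi(T_p^2)=\sum_j\|T_pc_{v_j}\|^2=\sum_j\|v_j\xi_p\|^2\le\|\xi_p\|^2.
\]
Thus $T_p\in\fn_\psi$ and $w\eta(T_p)=w\xi_p$ for all $w\in\fr$, whence $\xi_p=\eta(T_p)$. This proves the inclusion.

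If $\fa_\chi\subseteq\fs\subseteq\fa_\chi+B(\K_0)$ then $H=\{h:(h,h,0)\in\fs\}$, which determines $\K_0$. The restrictions to $\K_0^\perp$ of the third components of $\fs$ form $\fn_\psi\cap\fn_\psi^*$, which determines $\K_p$ and $N$. The first components then give $\eta$ on $\fn_\psi\cap\fn_\psi^*$, and polar decomposition gives it on $\fn_\psi$.
\end{proof}

\section{Noise algebras}\label{sec:3}

In this section we attach an It\^o algebra to each factorising algebra on Fock space, and show that nothing is lost in doing so.

\subsection*{Fock space}
Let $\F=\Gamma(\K)$ be the Boson Fock space over $\K$, with vacuum vector $\Omega$, vacuum state $\omega$ and exponential vectors $\ve(f)$. Let $\E$ be the span of the exponential vectors and $p_1$ the projection onto the one-particle space $\K$. For $\xi\in\K$ and a unitary $u$ on $\K$, the Weyl operator $W(\xi,u)$ is defined by
\[
W(\xi,u)\ve(f)=e^{-\|\xi\|^2/2-\ip\xi{uf}}\ve(uf+\xi).
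\]
We write $W(\xi):=W(\xi,1)$, and note that $W(0,u)$ is the second quantisation $\Gamma(u)$. Up to phases, these operators represent the Euclidean group, with law $(\xi,u)(\xi',u')=(\xi+u\xi',uu')$.

For $a=(\xi,\zeta,T)\in\fI(\K)$, let $X(a):=A^+(\xi)+A^-(\zeta)+\mathrm d\Gamma(T)$ on $\E$. Thus
\[
\ip{\ve(f)}{X(a)\ve(g)}=\bigl(\ip f\xi+\ip\zeta g+\ip f{Tg}\bigr)e^{\ip fg}.
\]
We use the following standard facts \cite[Section~20]{Par}.
\begin{enumerate}
\item[(F1)] For $\phi\in\E$, the linear map $a\mapsto X(a)\phi$ is continuous for the weak topology of $\F$.
\item[(F2)] If $a=(\xi,\xi,T)$ is self-adjoint then $X(a)$ is essentially self-adjoint. Its unitary group $V^a_s$ equals $W(g^a_s)$ up to a phase, where $g_s^a:=(\ri\int_0^se^{\ri rT}\xi\,\mathrm dr,\,e^{\ri sT})$. In particular, $V_s^a\E=\E$.
\item[(F3)] Self-adjoint triples $a$ and $b$ commute if and only if the groups $V^a$ and $V^b$ commute.
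\item[(F4)] $W(c)^*X(\xi,\zeta,T)W(c)=X(\xi+Tc,\zeta+T^*c,T)$ up to an additive constant, and $\Gamma(u)X(\xi,\zeta,T)\Gamma(u)^*=X(u\xi,u\zeta,uTu^*)$.
\end{enumerate}
For (F3), note that the Weyl operators with their phases form a faithful representation of a Banach--Lie group. Its Lie bracket is given by the relation
$[X(a),X(b)]=X(ab-ba)+\ip{\zeta_a}{\xi_b}-\ip{\zeta_b}{\xi_a}$.

\subsection*{Differentials}
Fix a projection-valued measure $P$ on $\R$, acting on $\K$, such that $P(\{t\})=0$ for all $t$. Let $\D$ be the von Neumann algebra that it generates, and set $\fI_P:=\{a\in\fI(\K):T_a\in\D'\}$. For an interval $I$, write $P_I:=P(I)$, $f_I:=P_If$ and $\F_I:=\Gamma(P_I\K)$. The \emph{cut} of $a\in\fI_P$ to $I$ is $a_I:=(P_I\xi_a,P_I\zeta_a,P_IT_a)$. A \emph{partition} is a finite partition $\Pi$ of $\R$ into intervals; it gives $\F=\bigotimes_{I\in\Pi}\F_I$. Operators on $\F_I$ are identified with their ampliations.

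\begin{defn}\label{defn:3.1}
A von Neumann algebra $M$ on $\F$ is a \emph{noise algebra} if $M=\overline{\bigotimes}_{I\in\Pi}M_I$ for every partition $\Pi$, where $M_I:=M\cap B(\F_I)$. Let $\fa(M)$ be the set of $a\in\fI_P$ such that
\begin{equation}\label{eq:3.1}
\ip{y^*\phi}{X(a)\phi'}=\ip{X(a^*)\phi}{y\phi'}\qquad\text{for all }y\in M'\text{ and }\phi,\phi'\in\E.
\end{equation}
\end{defn}

The commutant of a noise algebra is a noise algebra, by the commutation theorem for tensor products. For a $*$-invariant subspace $\fs$ of $\fI_P$, let $\M(\fs)$ be the von Neumann algebra generated by the groups $V^a$ with $a=a^*\in\fs$. Since $V_s^a=\bigotimes_IV_s^{a_I}$, this is a noise algebra whenever $\fs$ is invariant under cuts.

\begin{lemma}\label{lem:3.2}
Let $M$ be a noise algebra. Then $\fa(M)$ is a closed $*$-invariant subspace which is invariant under cuts. A self-adjoint $a\in\fI_P$ lies in $\fa(M)$ if and only if $V^a_s\in M$ for all $s$.
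\end{lemma}

\begin{proof}
Closedness follows from (F1), and $*$-invariance is clear. The last claim follows from (F2), by differentiating $s\mapsto\ip{V_s^a\phi}{yV_s^a\phi'}$. If the elementary tensor $\bigotimes_IV_s^{a_I}$ lies in $M$, then slicing shows that each factor does. This gives invariance under cuts.
\end{proof}

To produce elements of $\fa(M)$, we slice an operator into small pieces and add them up. For random variables, this procedure extracts the first chaos; see \cite{Tsi}. Let $\Pi_n$ be the partition determined by the points of $2^{-n}\mathbb Z\cap[-n,n]$. Then
\begin{equation}\label{eq:3.2}
\max_{I\in\Pi_n}\|f_I\|\to0\qquad\text{for all }f\in\K.
\end{equation}
Fix a free ultrafilter $\mathcal U$ on the natural numbers. For $S\in B(\K)$, let $E(S)$ be the ultraweak limit along $\mathcal U$ of $\sum_{I\in\Pi_n}P_ISP_I$. Then $E$ is a unital $\D'$-bimodule map onto $\D'$, and it annihilates rank-one operators by \eqref{eq:3.2}. The \emph{differential} of $x\in B(\F)$ is
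\[
\gamma(x):=\bigl(p_1x\Omega,\ p_1x^*\Omega,\ E(p_1xp_1)-\omega(x)1\bigr)\in\fI_P.
\]
The map $\gamma$ is linear and $*$-preserving.

\begin{lemma}\label{lem:3.3}
If $M$ is a noise algebra then $\gamma(M)\subseteq\fa(M)$.
\end{lemma}

\begin{proof}
Let $x\in M$. For $I\in\Pi_n$, let $x_I\in M_I$ be the slice of $x$ by the vacuum state outside $I$. Set $y_I:=x_I-\omega(x)1$ and $S_n:=\sum_{I\in\Pi_n}y_I\in M$. The vector $y_I\Omega$ is the component of $x\Omega$ in $\F_I\ominus\C\Omega$, and these subspaces are mutually orthogonal. Fix $f,g\in\K$ and let
\[
\delta_I:=\|f_I\|+\|g_I\|+\|y_I\Omega\|+\|y_I^*\Omega\|.
\]
Then $\sum_I\delta_I^2=O(1)$, where implied constants depend only on $x$, $f$ and $g$. Since $\ve(f_I)=\Omega+f_I+O(\|f_I\|^2)$, $\omega(y_I)=0$ and $\|y_I\|\le2\|x\|$,
\begin{align*}
m_I(f,g)&:=\ip{\ve(f_I)}{y_I\ve(g_I)}\\
&\phantom{:}=\ip{f_I}{p_1x\Omega}+\ip{p_1x^*\Omega}{g_I}
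+\ip{f_I}{(p_1xp_1-\omega(x))g_I}+O\bigl((\|f_I\|+\|g_I\|)\delta_I^2\bigr).
\end{align*}
Also $m_I(f,g)=O(\delta_I^2)$ and $\|y_I\ve(g_I)\|=O(\delta_I)$. By \eqref{eq:3.2},
\[
\ip{\ve(f)}{S_n\ve(g)}=e^{\ip fg}\sum_Ie^{-\ip{f_I}{g_I}}m_I(f,g)
\to\ip{\ve(f)}{X(\gamma(x))\ve(g)}
\]
along $\mathcal U$. Furthermore, as $\ve(g)$ is a product vector,
\[
\|S_n\ve(g)\|^2\le e^{\|g\|^2}\Bigl(\sum_I\|y_I\ve(g_I)\|^2+\Bigl(\sum_I|m_I(g,g)|\Bigr)^2\Bigr),
\]
which is bounded in $n$. So $S_n\phi\to X(\gamma(x))\phi$ weakly for all $\phi\in\E$, and likewise for $S_n^*$ and $\gamma(x)^*$. Each $S_n$ commutes with $M'$, and \eqref{eq:3.1} follows in the limit.
\end{proof}

\begin{propn}\label{prop:3.4}
If $M$ is a noise algebra then $\fa(M)$ is an It\^o algebra, and it is the closure of $\gamma(M)$.
\end{propn}

\begin{proof}
For $g=(\xi,u)$ with $u\in\D'$, set $\kappa(g):=(\xi,-u^*\xi,u-1)$. We have
$p_1W(g)p_1=e^{-\|\xi\|^2/2}(u-|\xi\rangle\langle u^*\xi|)$, and so $\gamma(W(g))=e^{-\|\xi\|^2/2}\kappa(g)$. Direct calculation gives
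\[
\kappa(gg')=\kappa(g)+\kappa(g')+\kappa(g)\kappa(g').
\]
Let $a,b\in\fa(M)$ be self-adjoint. By Lemma~\ref{lem:3.2}, both $\kappa(g_s^a)$ and $\kappa(g^a_s)\kappa(g^b_s)$ lie in $\gamma(M)$. As $s\to0$, we have $s^{-1}\kappa(g_s^a)\to\ri a$ in norm. Hence $a$ and $ab$ lie in the closure of $\gamma(M)$, which is contained in $\fa(M)$ by Lemma~\ref{lem:3.3}.
\end{proof}

\subsection*{Generation}
The following fact is familiar from the theory of product systems.

\begin{lemma}\label{lem:3.5}
Let $Q$ be an operator between two Fock spaces as above. Suppose that, for every partition, $Q=\bigotimes_IQ_I$ for contractions $Q_I$ with $Q_I\Omega=\Omega$. Then $Q=\Gamma(q)$, where $q:=p_1Qp_1$ intertwines the projection-valued measures.
\end{lemma}

\begin{proof}
The operator $Q$ maps $\F_I$ into the corresponding subspace for each $I$ in a partition, which gives the intertwining. As $Q_I^*\Omega=\Omega$ too,
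\[
\ip{\ve(f)}{Q\ve(g)}=\prod_{I\in\Pi_n}\Bigl(1+\ip{f_I}{qg_I}+O\bigl((\|f_I\|+\|g_I\|)^3\bigr)\Bigr)\to e^{\ip f{qg}}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:3.6}
Every noise algebra $M$ equals $\M(\fa(M))$.
\end{thm}

\begin{proof}
Write $M^0:=\M(\fa(M))$. By Lemma~\ref{lem:3.2}, this is a noise algebra with $M^0\subseteq M$ and $\fa(M^0)=\fa(M)$.

\emph{Step 1: cyclic subspaces.} Lemma~\ref{lem:3.5} applies to the projection $p'\in M'$ onto $[M\Omega]$. So $p'=\Gamma(e')$ for a projection $e'\in\D'$, whose range is $[p_1M\Omega]$. By Proposition~\ref{prop:3.4},
\begin{equation}\label{eq:3.3}
[M\Omega]=\Gamma\bigl([\xi_a:a\in\fa(M)]\bigr).
\end{equation}
In particular, $[M^0\Omega]=[M\Omega]$.

\emph{Step 2: the standard case.} Suppose that $\Omega$ is cyclic and separating for $M$. Its modular group $\Delta^{\ri s}$ is the tensor product of those of the algebras $M_I$. So $\Delta^{\ri s}=\Gamma(d_s)$ for unitaries $d_s\in\D'$. By (F4), conjugation by $\Gamma(d_s)$ permutes the groups $V^a$ which lie in $M$, and therefore preserves $M^0$. Takesaki's theorem gives an $\omega$-preserving conditional expectation of $M$ onto $M^0$. It is the identity, by Step~1.

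\emph{Step 3: a corner.} In general, let $p\in M$ be the projection onto $[M'\Omega]$. Step~1 for $M'$ gives $p=\Gamma(e)$ for a projection $e\in\D'$. Then $\gamma(p)=(0,0,e-1)$, so $M^0$ contains the group $\Gamma(e^{\ri s(1-e)})$. The projection onto its fixed vectors is $p$, so $p\in M^0$.

The projections $p$ and $p'$ commute, hence so do $e$ and $e'$. Let $R$ and $R_1$ be the restrictions of $pMp$ and $pM^0p$ to $pp'\F=\Gamma(ee'\K)$. Both are noise algebras, because $p$ and $p'$ factorise. The vacuum is cyclic for $R$. It is separating for $pMp$, so restriction is an isomorphism of $pMp$ onto $R$. The differential of the compression of $x$ by $\Gamma(ee')$ is the compression of $\gamma(x)$ by $ee'$. Thus, by Proposition~\ref{prop:3.4}, both $\fa(R)$ and $\fa(R_1)$ are the closure of the compression of $\fa(M)$. Step~2 now gives
\[
R=\M(\fa(R))=\M(\fa(R_1))\subseteq R_1.
\]
Therefore $pMp=pM^0p$.

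\emph{Step 4: the central support.} By Step~1,
\[
[Mp\F]=[M'M\Omega]=[M'M^0\Omega]=[M^0p\F].
\]
So $p$ has the same central support $z$ in $M$ and in $M^0$, and $z$ lies in the ultraweakly closed span of $M^0pM^0$. Step~3 shows that $(M^0pM^0)M(M^0pM^0)\subseteq M^0$. Hence $zM\subseteq M^0$. Note that $z\Omega=\Omega$.

\emph{Step 5: moving the vacuum.} For $c\in\K$, the algebra $W(c)^*MW(c)$ is a noise algebra, and $(W(c)^*MW(c))^0=W(c)^*M^0W(c)$ by (F4). Applying Step~4 to it, we obtain a central projection $z_c$ of $M$ such that $z_cM\subseteq M^0$ and $z_c\ve(c)=\ve(c)$. The exponential vectors are total, so $\bigvee_cz_c=1$ and $M=M^0$.
\end{proof}

Together with (F3), this gives an extension of Araki's duality theorem \cite{Ara}.

\begin{cor}\label{cor:3.7}
If $M$ is a noise algebra then $\fa(M')=\fa(M)'\cap\fI_P$.
\end{cor}

\section{Classification}\label{sec:4}

Characteristics $\chi$ on $\K$ are \emph{local} if each $P_I$ leaves $H$ and $\K_p$ invariant and restricts to a central element of $N$. Then $\fa_\chi\subseteq\fI_P$ is invariant under cuts, so $\M(\fa_\chi)$ is a noise algebra. On $\Gamma(\K_g)\ot\Gamma(\K_p)$ it equals $R(H)\wot\mathbb P(N,\eta)$, where
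\[
R(H):=\{W(\ri h):h\in H\}''\quad\text{and}\quad
\mathbb P(N,\eta):=\bigl\{W(\eta(e^{\ri T}-1),e^{\ri T}):T=T^*\in\fn_\psi\bigr\}''.
\]

\begin{thm}\label{thm:4.1}
The map $\chi\mapsto R(H)\wot\mathbb P(N,\eta)$ is a bijection from the local characteristics on $\K$ onto the noise algebras on $\Gamma(\K)$. The corresponding It\^o algebra is $\fa_\chi+(B(\K_0)\cap\D')$.
\end{thm}

\begin{proof}
Let $M$ be a noise algebra and set $\K_0:=\{\xi:(\xi,0,0)\in\fa(M)\}$, a closed $\D$-invariant subspace. Then $M$ contains $W(\K_0)$, which generates $B(\Gamma(\K_0))$. Similarly $M_I$ contains $B(\Gamma(P_I\K_0))$. Hence
\[
M=B(\Gamma(\K_0))\wot M_1
\]
for a noise algebra $M_1$ on $\Gamma(\K_0^\perp)$. Since $\fa(M_1)\subseteq\fa(M)$, Proposition~\ref{prop:2.3} applies to $\fa(M_1)$ and gives characteristics $(H_1,N,\eta)$. They are local, because $\fa(M_1)$ lies in $\fI_P$ and is invariant under cuts. Theorem~\ref{thm:3.6} now gives $M=R(\K_0\oplus H_1)\wot\mathbb P(N,\eta)$.

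Conversely, let $\chi$ be local and $M:=\M(\fa_\chi)$. Then $\fb_\chi\subseteq\fI_P$, and so $\fb_\chi\subseteq\fa(M')$ by (F3). By Corollary~\ref{cor:3.7} and Proposition~\ref{prop:2.4},
\[
\fa_\chi\subseteq\fa(M)\subseteq\fb_\chi'\subseteq\fa_\chi+B(\K_0),
\]
and $\fa(M)$ determines $\chi$. The last claim follows because $M\supseteq B(\Gamma(\K_0))$.
\end{proof}

\begin{propn}\label{prop:4.2}
Let $M$ be the noise algebra with characteristics $\chi$.
\begin{enumerate}
\item[(a)] The vacuum is cyclic if and only if $[H]=\K_g$ and $[\eta(\fn_\psi)]=\K_p$.
\item[(b)] The vacuum is separating if and only if $H\cap\ri H=\{0\}$ and $\psi$ is faithful.
\item[(c)] $M$ is a factor if and only if $H\cap H'=\{0\}$ and $\psi(z)=\infty$ for every non-zero central projection $z$ of $N$.
\end{enumerate}
\end{propn}

\begin{proof}
(a) Use \eqref{eq:3.3}, noting that $\eta(\fn_\psi^*\fn_\psi)=\fn_\psi^*\eta(\fn_\psi)$ is total in $[\eta(\fn_\psi)]$.

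(b) If $\Omega$ is not separating then Step~3 above gives a non-zero self-adjoint element $(0,0,T)$ of $\fa(M)$. Conversely, such an element gives a non-trivial unitary group in $M$ which fixes $\Omega$. By Theorem~\ref{thm:4.1}, one exists exactly when $\K_0\ne\{0\}$ or $\psi$ is not faithful.

(c) The centre of $M$ is a noise algebra, with It\^o algebra $\fa(M)\cap\fa(M)'$. The self-adjoint elements of this are the triples $(h+\eta(T),h+\eta(T),T)$ with $h\in H\cap H'$ and $T=T^*\in\fn_\psi$ central. Indeed, such a $T$ satisfies $T\eta(S)=S\eta(T)$ and $\ip{\eta(T)}{\eta(S)}=\psi(TS)\in\R$ for all $S=S^*\in\fn_\psi$, and the converse is immediate. A non-zero central $T\in\fn_\psi$ has a non-zero spectral projection of finite weight. Now apply Theorem~\ref{thm:3.6}.
\end{proof}

Neither a Fock space nor a state appears in the hypotheses of the next result.

\begin{cor}\label{cor:4.3}
Let $M$ be a factor with separable predual, and let subfactors $M_A$ be given for the Borel sets $A\subseteq\R$. Suppose that $M_\R=M$, that $M_{\{t\}}=\C$ for all $t$, that $M_{A\cup B}=M_A\wot M_B$ for disjoint $A$ and $B$, and that $M_{\bigcup A_n}=\bigvee M_{A_n}$ for all sequences. Then $M$ is isomorphic to a noise algebra $R(H)\wot\mathbb P(N,\eta)$, with $M_A$ corresponding to the part which acts on $\Gamma(P(A)\K)$.
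\end{cor}

\begin{proof}
Put $M$ in standard form, with modular conjugation $J$. Then $\mathcal B_A:=M_A\vee JM_AJ$ is the type~I factor $B(L^2(M_A))\ot1$, with commutant $\mathcal B_{\R\setminus A}$. The map $A\mapsto\mathcal B_A$ preserves countable unions. Its image is therefore a Boolean algebra of type~I factors, which is complete by separability. It is non-atomic, since repeated bisection would concentrate an atom at a point.

By \cite[Theorem~6.1]{ArW} and \cite{Vid}, every complete non-atomic Boolean algebra of type~I factors on a separable Hilbert space is unitarily equivalent to the family $B(\Gamma(e\K))\ot1$, where $e$ runs through the projections of a diffuse abelian von Neumann algebra on some space $\K$. Thus $\mathcal B_A=B(\Gamma(P(A)\K))$ for a projection-valued measure $P$ without atoms. Now $M$ is a noise algebra, and Theorem~\ref{thm:4.1} applies.
\end{proof}

\subsection*{Stationary noises}
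From now on, $\K=L^2(\R;K)$ and $P_I$ is multiplication by $1_I$. Let $\sigma_t$ be conjugation by the second quantised right shift. A noise algebra $M$ is \emph{stationary} if $\sigma_t(M)=M$ for all $t$, and then we set
\[
\fa_0(M):=\{a\in\fI(K):1_{[0,1)}a\in\fa(M)\}.
\]
For a $*$-invariant subspace $\fs$ of $\fI(K)$, let $\mathcal N(\fs)$ be the stationary noise algebra generated by the groups $V^{1_Ia}$, where $a=a^*\in\fs$ and $I$ is a bounded interval.

\begin{thm}\label{thm:4.4}
The map $\chi\mapsto\mathcal N(\fa_\chi)$ is a bijection from the characteristics on $K$ onto the stationary noise algebras, and Proposition~\ref{prop:4.2} holds for it, with $K$ in place of $\K$. Furthermore, every stationary noise algebra satisfies
\[
M=\mathcal N(\fa_0(M))\qquad\text{and}\qquad\fa_0(M')=\fa_0(M)'.
\]
\end{thm}

\begin{proof}
Let $M$ be stationary, let $a\in\fa(M)$ and let $I$ be a bounded interval. Since $\fa(M)$ is invariant under cuts and shifts, it contains every cyclic rotation of $a_I$ within $I$. Averaging over rotations, it contains $1_I\bar a$, where $\bar a$ is the mean of $a$ over $I$. Cutting and shifting again, it contains $1_{I'}\bar a$ for every bounded interval $I'$, so $\bar a\in\fa_0(M)$. Dyadic step approximations converge to $a$. Hence the $\fa_0(M)$-valued step functions are dense in $\fa(M)$. The displayed identities now follow from Theorem~\ref{thm:3.6} and Corollary~\ref{cor:3.7}.

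The space $\fa_0(M)$ is an It\^o algebra on $K$. Let $K_0:=\{\xi:(\xi,0,0)\in\fa_0(M)\}$. Split off the factor $B(\Gamma(L^2(\R;K_0)))$ as in Theorem~\ref{thm:4.1}, and apply Proposition~\ref{prop:2.3} to what remains. This gives $M=\mathcal N(\fa_\chi)$ for some $\chi$. Conversely, if $M=\mathcal N(\fa_\chi)$ then $\fb_\chi\subseteq\fa_0(M')$. So $\fa_0(M)=\fa_\chi+B(K_0)$ by Proposition~\ref{prop:2.4}, and this determines $\chi$. Finally, by averaging, the conditions on $\fa(M)$ used to prove Proposition~\ref{prop:4.2} are equivalent to the same conditions on $\fa_0(M)$.
\end{proof}

The following is the notion of white noise in \cite{HKK}, for tensor independence and with faithfulness of the state relaxed.

\begin{defn}\label{defn:4.5}
Let $M$ be a von Neumann algebra with separable predual, $\varphi$ a normal state with faithful GNS representation, and $\sigma$ a continuous $\varphi$-preserving flow. Let $(M_I)$ be an increasing family of von Neumann subalgebras indexed by the intervals $[r,t)$, possibly unbounded. Suppose that $\sigma_t(M_I)=M_{I+t}$ and $(M,\varphi)=\overline{\bigotimes}_{I\in\Pi}(M_I,\varphi)$ for every partition into such intervals. A \emph{cocycle} is a strongly continuous family of unitaries $u_t\in M_{[0,t)}$ with $u_{r+t}=\sigma_r(u_t)u_r$. The system is a \emph{white noise} if $M$ is generated by the translates $\sigma_r(u_t)$ of its cocycles. Isomorphisms are required to preserve $\varphi$, $\sigma$ and each $M_I$.
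\end{defn}

\begin{thm}\label{thm:4.6}
Every white noise is isomorphic to $\mathcal N(\fa_\chi)$, with the vacuum state, for characteristics such that $[H]=K_g$ and $[\eta(\fn_\psi)]=K_p$. All such characteristics occur. The unitary equivalence class of $H\subseteq K_g$ and the isomorphism class of $(N,\psi)$ form a complete invariant.
\end{thm}

\begin{proof}
The first step is Arveson's argument for type~I product systems \cite{Arv}. For cocycles $u$ and $u'$, we have $\varphi(u_t^*u'_t)=e^{tc(u,u')}$ for a conditionally positive definite kernel $c$. Hence
\[
c(u,u')=c(u,1)+c(1,u')+\ip{k(u)}{k(u')},
\]
where the vectors $k(u)$ are total in a Hilbert space $K$ and $k(1)=0$. Cocycles are closed under pointwise products and adjoints. So the products $y=\prod_j\sigma_{t_j}(u^j_{t_{j+1}-t_j})$, for $t_0<\dots<t_n$, form a group which generates $M$. The prescription
\[
y\Omega_\varphi\mapsto\exp\Bigl(\sum_j(t_{j+1}-t_j)c(1,u^j)\Bigr)\,\ve\Bigl(\sum_j1_{[t_j,t_{j+1})}k(u^j)\Bigr)
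\]
preserves inner products. Exponential vectors of step functions with values in a total set containing $0$ are total \cite{Ske}. We therefore obtain a unitary from the GNS space onto $\Gamma(L^2(\R;K))$, which intertwines the flows. The products $y$ supported in $I$ lie in $M_I$ and act on $\F_I$. Over any partition these products generate $M$, so those supported in $I$ generate $M_I$. Thus $M$ is a stationary noise algebra with cyclic vacuum, and Theorem~\ref{thm:4.4} applies. Conversely, $\mathcal N(\fa_\chi)$ is generated by translates of the cocycles $t\mapsto V_s^{1_{[0,t)}a}$.

An isomorphism of white noises is implemented by a unitary which satisfies the hypotheses of Lemma~\ref{lem:3.5}. The resulting one-particle unitary intertwines the cuts and the shifts, so it acts pointwise as a unitary between the spaces $K$. It carries one set of characteristics to the other, by uniqueness in Theorem~\ref{thm:4.4}. The converse holds because $(K_p,\eta)$ is the GNS representation of $\psi$.
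\end{proof}

\subsection*{Cocycles adapted to a noise}
We recall some facts from \cite[Section~3]{BGLZ}. The Hudson--Parthasarathy (HP) cocycles $U$ on a system space $\mathfrak h$ correspond bijectively to their generators
\begin{equation}\label{eq:4.1}
F=\begin{bmatrix}-\ri h-\frac12L^*L&-L^*Z\\ L&Z-1\end{bmatrix}\in B\bigl((\C\oplus K)\ot\mathfrak h\bigr),
\end{equation}
where $h$ is self-adjoint and $Z$ is unitary. The cocycle solves the quantum Langevin equation with coefficient $F$, and satisfies $U_{r+t}=\sigma_r(U_t)U_r$. The semigroup $x\mapsto(\id\ot\omega)(U_t^*(x\ot1)U_t)$ has generator
\begin{equation}\label{eq:4.2}
x\mapsto\ri[h,x]+L^*(1\ot x)L-\tfrac12\{L^*L,x\}.
\end{equation}
The \emph{entries} of $F$ are the triples of the operators $(1\ot\langle u|)F(1\ot|v\rangle)$, for $u,v\in\mathfrak h$.

\begin{propn}\label{prop:4.7}
Let $M$ be a stationary noise algebra. An HP cocycle takes its values in $B(\mathfrak h)\wot M$ if and only if the entries of its generator lie in $\fa_0(M)$.
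\end{propn}

\begin{proof}
For $b=b^*\in\fa_0(M')$ and $s\in\R$, let $w_t:=V_s^{1_{[0,t)}b}$. This is an HP cocycle on $\C$, whose generator $f$ has triple $\kappa(g^b_s)\in\fa_0(M')$. The translates of these cocycles generate $M'$, and these triples span a dense subspace of $\fa_0(M')$. By the quantum It\^o formula, $w_tU_t$ and $U_tw_t$ are HP cocycles with generators $f+F+f\bullet F$ and $f+F+F\bullet f$. So they are equal if and only if every entry of $F$ commutes with $\kappa(g_s^b)$. In that case the cocycle relation and adaptedness show that $U_t$ commutes with all translates of $w$. The result follows, as $\fa_0(M')'=\fa_0(M)$.
\end{proof}

\begin{rem}
The quasifree noise of \cite{BGLZ} with covariance amplitude $\Sigma$ and doubling map $\iota$ is the case $K=K_g=\mathsf k\oplus\overline{\mathsf k}$ and $H=\ri\Sigma\iota(\mathsf k)$.
\end{rem}

\section{Stationary dilations and quantum random walks}\label{sec:5}

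Fix a faithful state $\rho$ on the algebra $\Mat$ of $d\times d$ matrices. Let its density matrix be $\varrho=\operatorname{diag}(\varrho_1,\dots,\varrho_d)$, and set $r_{kl}:=\varrho_l/\varrho_k$. We write $x$ for $x\ot1$ when no confusion can arise.

\begin{defn}\label{defn:5.1}
A \emph{thermal channel} is a map $\Phi(x)=(\id\ot\varphi)(u^*xu)$ on $\Mat$, where $\varphi$ is a faithful normal state on a von Neumann algebra $Q$ and $u\in\Mat(Q)$ is a unitary in the centraliser of $\rho\ot\varphi$. The last condition means that $\sigma^\varphi_s(u_{kl})=r_{kl}^{\ri s}u_{kl}$. The channel has \emph{type~I particles} if $Q=B(\mathfrak p)$ for a Hilbert space $\mathfrak p$.

A \emph{stationary dilation} of a semigroup $(\Phi_t)_{t\ge0}$ on $\Mat$ is a von Neumann algebra containing $\Mat$ unitally, with a faithful normal state extending $\rho$, a state-preserving conditional expectation $\mathbb E$ onto $\Mat$, and a state-preserving flow $\alpha$ such that $\Phi_t=\mathbb E\circ\alpha_t|_{\Mat}$.
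\end{defn}

For Gibbs states at a common temperature, the centraliser condition is conservation of energy. The powers of $\Phi$ form the reduced dynamics of the quantum random walk generated by $u$. For $V\in\Mat$, write $\LL_V(x):=V^*xV-\frac12\{V^*V,x\}$.

\begin{thm}\label{thm:5.2}
Let $\Phi_t=e^{t\LL}$ be a semigroup of unital completely positive maps on $\Mat$. The following are equivalent.
\begin{enumerate}
\item[(i)] The semigroup has a stationary dilation.
\item[(ii)] $\LL=\lim_nn(\Phi^{(n)}-\id)$ for a sequence of thermal channels $\Phi^{(n)}$.
\item[(iii)] The generator has the form
\begin{equation}\label{eq:5.1}
\LL(x)=\ri[h,x]+\sum_{j=1}^m\bigl(\LL_{V_j}+\mu_j\LL_{V_j^*}\bigr)(x)
+(\id\ot\psi)\bigl(v^*xv-\tfrac12\{v^*v,x\}\bigr).
\end{equation}
Here $h=h^*$ commutes with $\varrho$; each $\mu_j>0$ and $\varrho V_j\varrho^{-1}=\mu_j^{-1}V_j$; $\psi$ is a faithful normal semifinite weight on a von Neumann algebra $N$; and $1+v\in\Mat(N)$ is unitary, with $v_{kl}\in\fn_\psi$ and $\sigma_s^\psi(v_{kl})=r_{kl}^{\ri s}v_{kl}$.
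\item[(iv)] There are a stationary noise algebra $M$ with cyclic and separating vacuum, and an HP cocycle $U$ with values in the centraliser of $\rho\ot\omega$ in $\Mat\ot M$, such that $\Phi_t(x)=(\id\ot\omega)(U_t^*xU_t)$.
\end{enumerate}
\end{thm}

By Theorem~\ref{thm:4.4}, the noise in (iv) is the tensor product of a faithful quasifree noise and the Poisson noise of a faithful weight.

The proof passes through Sch\"urmann's description of L\'evy processes on the non-commutative unitary group \cite{Sch}, to which we add a KMS condition. Let $\A$ be the non-unital $*$-algebra with generators $\sv_{kl}$ and the relations which make the matrix $1+\sv$ unitary:
\[
\sv+\sv^*+\sv^*\sv=0=\sv+\sv^*+\sv\sv^*.
\]
Give $\sv_{kl}$ degree $r_{kl}$ and $\sv_{kl}^*$ degree $r_{kl}^{-1}$, with degrees multiplying along words. The relations are homogeneous, so $\A$ is graded.

\begin{defn}\label{defn:5.3}
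A \emph{KMS triple} $(K,\pi,\eta)$ consists of a $*$-representation $\pi:\A\to B(K)$ and a linear map $\eta:\A\to K$ with dense range, such that $\eta(ab)=\pi(a)\eta(b)$ and
\begin{equation}\label{eq:5.2}
\ip{\eta(a^*)}{\eta(b)}=\alpha\ip{\eta(b^*)}{\eta(a)}\qquad\text{whenever $a$ has degree $\alpha$}.
\end{equation}
A map $\LL$ is \emph{admissible} if it has the form \eqref{eq:4.2}, where $h=h^*$ commutes with $\varrho$ and $L=(\eta(\sv_{kl}))$ for a KMS triple.
\end{defn}

Using \eqref{eq:5.2} twice shows that elements of different degrees have orthogonal images under $\eta$. So there is a positive self-adjoint operator $\delta$ on $K$ and, by \eqref{eq:5.2} again, an anti-unitary involution $J$ such that
\[
\delta\eta(a)=\alpha\eta(a)\quad\text{and}\quad J\eta(a)=\alpha^{-1/2}\eta(a^*)
\qquad\text{whenever $a$ has degree $\alpha$}.
\]
Evaluating on homogeneous elements gives
\begin{equation}\label{eq:5.3}
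J\pi(b)J\eta(a)=\pi(a)J\eta(b)\qquad\text{for all }a,b\in\A.
\end{equation}

\begin{lemma}\label{lem:5.4}
If \textup{(ii)} holds then $\LL$ is admissible.
\end{lemma}

\begin{proof}
Let $\Phi=\Phi^{(n)}$ be given by $(Q,\varphi,u)$; we suppress the index $n$. For $x\in\Mat$,
\[
(\rho\ot\varphi)\bigl(|xu-ux|^2\bigr)=\rho\bigl(\Phi(x^*x)-\Phi(x^*)x-x^*\Phi(x)+x^*x\bigr)=O(1/n).
\]
Taking $x$ to be a matrix unit shows that $\varphi(|u_{kl}|^2)$ and $\varphi(|u_{kk}-u_{ll}|^2)$ are $O(1/n)$ for $k\ne l$. The entry $u_{11}$ lies in the centraliser of $\varphi$, which is a finite algebra. So $u_{11}=w|u_{11}|$ for a unitary $w$ in this centraliser. Replacing $u$ by $(1\ot w^*)u$ changes neither $\Phi$ nor these estimates, so we may assume that $u_{11}\ge0$. Then
\[
(1-u_{11})^2\le1-u_{11}^2=\sum_{k>1}|u_{k1}|^2.
\]
Hence $v:=u-1$ satisfies $\varphi(|v_{kl}|^2)=O(1/n)$ for all $k$ and $l$.

Let $\pi_n:\A\to Q$ be the $*$-homomorphism sending $\sv$ to $v$. For each $a\in\A$, the norms $\|\pi_n(a)\|$ are bounded in $n$. Since $\sv^*=-(1+\sv^*)\sv$, the algebra $\A$ is spanned by words which end in some $\sv_{kl}$. Therefore
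\[
\ip ab:=\lim_{\mathcal U}\,n\varphi\bigl(\pi_n(a)^*\pi_n(b)\bigr)
\]
is a finite positive semidefinite form, for which left multiplications are bounded. Separation and completion give $(K,\pi,\eta)$, and \eqref{eq:5.2} follows from the KMS condition for each $\varphi$. Finally,
\[
u^*xu-x=v^*xv-\tfrac12\{v^*v,x\}+\tfrac12[x,v-v^*].
\]
Apply $n(\id\ot\varphi)$. The first two terms on the right converge along $\mathcal U$ to the last two terms of \eqref{eq:4.2}. The third becomes $\ri[h_n,x]$, where $h_n=h_n^*$ commutes with $\varrho$. It must also converge, and such derivations form a finite-dimensional real vector space. So its limit has the same form.
\end{proof}

\begin{lemma}\label{lem:5.5}
If $\LL$ is admissible then \textup{(iv)} holds.
\end{lemma}

\begin{proof}
For $a,b\in\A$, set
\[
\hat a:=(\eta(a),\eta(a^*),\pi(a))\qquad\text{and}\qquad\check b:=(J\eta(b),J\eta(b^*),J\pi(b)J).
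\]
By \eqref{eq:5.3}, $\hat a\check b=\check b\hat a$. If $a$ and $b$ have degrees $\alpha$ and $\beta$, then $\ip{\eta(a^*)}{J\eta(b)}$ and $\ip{J\eta(b^*)}{\eta(a)}$ are the multiples $\alpha\beta^{-1/2}$ and $\beta^{1/2}$ of $\ip{\eta(b)}{\eta(a)}$. The latter vanishes unless $\alpha=\beta$. So $\hat a$ and $\check b$ commute. Let $M:=\mathcal N(\{\hat a:a\in\A\})$. Then $\hat a\in\fa_0(M)$ and $\check b\in\fa_0(M')$. By \eqref{eq:3.3}, the vacuum is cyclic for both $M$ and $M'$.

Let $S$ be the closed Tomita operator of $(M,\Omega)$. If $c=c^*\in\fa(M)$ then $(\ri s)^{-1}(V_s^c-1)\Omega$ and its image under $S$ both converge to $\xi_c$ as $s\to0$. Hence $S\xi_c=\zeta_c$ for all $c\in\fa(M)$. Similarly, $S^*\xi_c=\zeta_c$ for all $c\in\fa(M')$. For $a$ of degree $\alpha$, this gives
\[
S(1_I\eta(a))=\alpha^{1/2}1_IJ\eta(a)\qquad\text{and}\qquad S^*(1_IJ\eta(a))=\alpha^{1/2}1_I\eta(a).
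\]
So the modular operator multiplies $1_I\eta(a)$ by $\alpha$. By Lemma~\ref{lem:3.5}, $\Delta^{\ri s}=\Gamma(1\ot\delta^{\ri s})$.

Define $F$ by \eqref{eq:4.1}, with $Z:=1+(\pi(\sv_{kl}))$, and let $U$ be its HP cocycle. Applying $\eta$ to $\sv^*=-(1+\sv^*)\sv$ gives $\eta(\sv^*)=-Z^*L$, so the $(k,l)$ entry of $F$ is $\hat\sv_{kl}$. By Proposition~\ref{prop:4.7}, $U_t\in\Mat\ot M$. Since $\sv_{kl}$ has degree $r_{kl}$, the generator $F$ commutes with $(1\oplus\delta^{\ri s})\ot\varrho^{\ri s}$. By uniqueness of the cocycle, $U_t$ commutes with $\varrho^{\ri s}\ot\Delta^{\ri s}$, so it lies in the centraliser. Its reduced semigroup has generator $\LL$, by \eqref{eq:4.2}.
\end{proof}

\begin{lemma}\label{lem:5.6}
A map $\LL$ is admissible if and only if it has the form \eqref{eq:5.1}.
\end{lemma}

\begin{proof}
Given a KMS triple, let $K_p:=[\eta(\A^2)]=[\pi(\A)K]$ and $K_g:=K_p^\perp$. Both subspaces are invariant under $\pi(\A)$, $\delta^{\ri s}$ and $J$. Write $\eta=\eta_g+\eta_p$ accordingly. The dissipative part of \eqref{eq:4.2} is the sum of the contributions of $\eta_g$ and $\eta_p$.

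If $\eta_p(a)=0$ then $\pi(a)=0$, by \eqref{eq:5.3}, and $\eta_p(a^*)=J\delta^{1/2}\eta_p(a)=0$. So $\eta_p(\A)$ inherits the $*$-algebra structure of $\A$. Its left multiplications are bounded and its products span a dense subspace of $K_p$. Its involution has closure $J\delta^{1/2}$, since $\eta_p(\A)$ is spanned by a total set of eigenvectors of $\delta$. Thus $\eta_p(\A)$ is a left Hilbert algebra. The associated faithful normal semifinite weight $\psi$ on $N:=(\pi(\A)|_{K_p})''$ satisfies $\psi(\pi(a)^*\pi(b))=\ip{\eta_p(a)}{\eta_p(b)}$ and has modular operator $\delta|_{K_p}$ \cite[Theorem~VII.2.5]{Tak}. With $v_{kl}:=\pi(\sv_{kl})$, this gives the last term of \eqref{eq:5.1}.

The map $\eta_g$ vanishes on products. So the vectors $\ell_{kl}:=\eta_g(\sv_{kl})$ span $K_g$, and $\eta_g(\sv_{kl}^*)=-\ell_{lk}$. Hence
\[
\delta\ell_{kl}=r_{kl}\ell_{kl}\qquad\text{and}\qquad J\ell_{kl}=-r_{kl}^{-1/2}\ell_{lk}.
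\]
For $f\in K_g$, let $V(f)$ be the matrix $(\ip f{\ell_{kl}})$. If $\delta f=\mu f$ then $\varrho V(f)\varrho^{-1}=\mu^{-1}V(f)$ and $V(Jf)=-\mu^{1/2}V(f)^*$. The contribution of $\eta_g$ is $\sum_j\LL_{V(f_j)}$ for any orthonormal basis $(f_j)$ of $K_g$. Averaging over an eigenbasis $(f_j)$ of $\delta$ and the basis $(Jf_j)$ gives the middle term of \eqref{eq:5.1}, with $V_j:=2^{-1/2}V(f_j)$.

For the converse, note that sums of admissible maps are admissible: take the direct sum of the triples and restrict to the closure of the range of $\eta$. For the last term of \eqref{eq:5.1}, send $\sv$ to $v$ and compose with the GNS map of $\psi$. The image of $\A$ lies in $\fn_\psi\cap\fn_\psi^*$, and homogeneous elements give eigenvectors of the modular operator, so \eqref{eq:5.2} holds. For a term $\LL_V+\mu\LL_{V^*}$, use the two-level particle of \cite{AtJ}. Let $\varphi$ have density $(1+\mu)^{-1}\operatorname{diag}(1,\mu)$, and let
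\[
u_n:=\exp\Bigl(\ri\sqrt{(1+\mu)/n}\,\bigl(V\ot e_{21}+V^*\ot e_{12}\bigr)\Bigr).
\]
Then $u_n$ lies in the centraliser. Expansion to second order shows that the resulting thermal channels satisfy (ii) with limit $\LL_V+\mu\LL_{V^*}$. This map is therefore admissible, by Lemma~\ref{lem:5.4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:5.2}]
Suppose that (i) holds, and fix $t>0$. Form the crossed product of the dilation by the automorphism $\alpha_t$, with the dual state. The unitary implementing $\alpha_t$ lies in the centraliser. The crossed product has the form $\Mat\ot Q$, where $Q$ is the relative commutant of $\Mat$. The state-preserving conditional expectation onto $\Mat$ maps $Q$ to the scalars, so it equals $\id\ot\varphi$ and the state is $\rho\ot\varphi$. Thus $\Phi_t$ is a thermal channel, and (ii) holds with $\Phi^{(n)}=\Phi_{1/n}$.

By the three lemmas, (ii) implies admissibility, which is equivalent to (iii) and implies (iv). If (iv) holds then $\alpha_t(y):=U_t^*\sigma_t(y)U_t$ defines a continuous semigroup of automorphisms of $\Mat\ot M$ which preserve $\rho\ot\omega$. It extends to a flow, and this gives (i).
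\end{proof}

\begin{rem}
The dilation obtained from (iv) is Markov, because $U_t$ is adapted to $[0,t)$. The proof uses (i) only at individual times. So, by \cite[Theorem~4.4]{HaM}, the conditions are also equivalent to factorisability of every $\Phi_t$.
\end{rem}

\subsection*{Particles of type I}
The particles in \cite{AtJ,BGLZ} have observable algebra $B(\mathfrak p)$. We finish by showing that such particles do not suffice in (ii), even at infinite temperature and even if they vary with $n$.

Let $\mathcal C_m$ be the closure of the set of Gram matrices $(\operatorname{tr}(w_k^*w_l))$ of $m$-tuples of unitary matrices, where $\operatorname{tr}$ is the normalised trace. This set is convex \cite{DyJ}. By Kirchberg's theorem \cite[Proposition~4.6]{Kir} and the negative solution of Connes' embedding problem \cite{JNVWY}, there are $m$ and unitaries $w_1,\dots,w_m$ in a von Neumann algebra $N$, with faithful normal tracial state $\tau$, such that
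\begin{equation}\label{eq:5.4}
\bigl(\tau(w_k^*w_l)\bigr)\notin\mathcal C_m.
\end{equation}

\begin{thm}\label{thm:5.7}
Let $d=4m$ and let $\rho$ be the normalised trace. There is a generator $\LL$ on $\Mat$ which satisfies the conditions of Theorem~\ref{thm:5.2}, but which is not of the form $\lim_nn(\Phi^{(n)}-\id)$ for any thermal channels $\Phi^{(n)}$ with type~I particles.
\end{thm}

\begin{proof}
Index the basis of $\C^d$ by pairs $\alpha=(k,\lambda)$, where $1\le k\le m$ and $\lambda^4=1$. Set $w_\alpha:=\lambda w_k$ and $w:=\operatorname{diag}(w_\alpha)$, and let $\LL(x):=(\id\ot\tau)(w^*xw)-x$. Then $\id+\LL/n$ is a thermal channel, with particle algebra $\C\oplus N$, so (ii) holds.

Suppose that $\LL$ is such a limit, for channels given by $(B(\mathfrak p),\varphi,u)$; again we suppress $n$. The entries of $u$ lie in the centraliser $Q_\varphi$. This is a direct sum of matrix algebras, on which $\varphi$ is a trace. Comparing the $(\alpha,\beta)$ entries of the images of $e_{\alpha\beta}$ gives
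\[
n\bigl(\varphi(u_{\alpha\alpha}^*u_{\beta\beta})-1\bigr)\to\tau(w_\alpha^*w_\beta)-1.
\]
In particular, $\varphi(1-|u_{\alpha\alpha}|)=o(1/n)$. So the same limits hold with $u_{\alpha\alpha}$ replaced by a unitary $z_\alpha\in Q_\varphi$ such that $u_{\alpha\alpha}=z_\alpha|u_{\alpha\alpha}|$. Write $\ip xy_n:=n\varphi(x^*y)$. For scalars with $\sum c_\alpha=\sum c'_\alpha=0$, it follows that
\begin{equation}\label{eq:5.5}
\Bigl\langle\sum c_\alpha z_\alpha,\sum c'_\beta z_\beta\Bigr\rangle_n
\to\tau\Bigl(\Bigl(\sum c_\alpha w_\alpha\Bigr)^*\sum c'_\beta w_\beta\Bigr).
\end{equation}
For bounded sequences, write $x\approx y$ if $\|x-y\|_n\to0$. This relation respects sums, products and adjoints. Define contractions
\[
a:=\tfrac14\sum_\lambda z_{(1,\lambda)}\qquad\text{and}\qquad b_k:=\tfrac14\sum_\lambda\overline\lambda\,z_{(k,\lambda)}.
\]
By \eqref{eq:5.5}, $z_{(k,\lambda)}\approx a+\lambda b_k$ and $\ip{b_k}{b_l}_n\to\tau(w_k^*w_l)$. Averaging the relations $z^*z=1=zz^*$ against $1$ and $\overline\lambda$ gives
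\[
a^*a+b_k^*b_k\approx1\approx aa^*+b_kb_k^*\qquad\text{and}\qquad a^*b_k\approx0\approx b_ka^*.
\]
Thus $y:=1-a^*a$ satisfies $y(1-y)\approx b_1^*b_1a^*a\approx0$. Its spectral projection $p:=1_{[1/2,1]}(y)$ satisfies $|y-p|\le2y(1-y)$, so $p\approx y$. Consequently
\[
b_k^*b_k\approx p,\qquad b_kp\approx b_k\qquad\text{and}\qquad b_1b_1^*b_k\approx b_k.
\]
The first of these shows that $\|p\|_n$ is bounded. The contractions $x_k:=pb_1^*b_kp$ satisfy $x_k^*x_l\approx b_k^*b_l$, and therefore
\[
n\varphi(x_k^*x_l)=\ip p{x_k^*x_l}_n=\ip{b_kp}{b_l}_n+o(1)\to\tau(w_k^*w_l).
\]
Similarly, $n\varphi(p)=\ip{b_1p}{b_1}_n+o(1)\to1$. So, for the normalised trace of $pQ_\varphi p$, the Gram matrices of $x_1,\dots,x_m$ converge to $(\tau(w_k^*w_l))$. The diagonal entries tend to $1$, so we may replace each $x_k$ by a unitary from its polar decomposition without changing the limit. As $pQ_\varphi p$ is a direct sum of matrix algebras, the resulting Gram matrices lie in the closed convex set $\mathcal C_m$. This contradicts \eqref{eq:5.4}.
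\end{proof}

\end{document}
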